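# Poisson statistics for generic integrable systems and the Boltzmann–Grad limit of the periodic quantum Lorentz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Berry–Tabor conjecture, including the exponential gap law, for the Laplacian on almost every smooth or analytic simple surface of revolution. We also prove it for almost every homogeneous Hamiltonian on a torus of any dimension $d\ge2$. We then show that Poisson statistics imply the Griffin–Marklof limit for the periodic quantum Lorentz gas, at all times and all coupling strengths. That limit therefore holds unconditionally for almost every dispersion relation. We prove that the limit process is ballistic. For the exact Laplacian and every lattice, we prove that no Boltzmann–Grad limit obeys a linear Boltzmann equation with nonzero collision rate.

Throughout, $d\ge2$, $\mathrm e(x)=e^{2\pi ix}$, $\hat p=p/|p|$ and $D_x=\nabla/2\pi i$. Inner products are antilinear in the first variable.

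## 1. Introduction

### 1.1 Previous results

Eng and Erdős [EE] derived the linear Boltzmann equation for a quantum particle among random scatterers of low density. For periodic scatterers, Griffin and Marklof proved convergence up to second order in the coupling [GM1]. In [GM2] they found a full limit process, different from Boltzmann's. Their derivation requires small coupling, depending on the time. It also assumes that the Bloch momenta may be replaced by a Poisson process throughout the perturbation series. They ask for an unconditional treatment, and for the diffusive nature of their process. The limit is still described as unidentified in [GS].

Their assumption is a form of the Berry–Tabor conjecture [BT], which says that the levels of a generic integrable system have Poisson statistics. The best known results are of two kinds.

* Poisson *pair* correlation holds for various quadratic spectra, by Sarnak [Sa], Eskin–Margulis–Mozes [EMM], Marklof [Mar], Kim–Marklof–Welsh [KMW] and Lutsko [Lu]. VanderKam [VdK] obtained correlations of order at most $d/2$ for almost every flat $d$-torus.
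* Sinai [Si], Major [Maj] and Minami [Mi] proved the full Poisson law for planar lattice points near a random curve. Their curves are not twice differentiable, so they do not come from smooth Hamiltonians.

To my knowledge, the Poisson law and the exponential gap distribution were not known for any Laplacian, or for any smooth Hamiltonian of the type considered here. See the introduction of [KMW].

### 1.2 Level statistics

Let $\mathsf m_1,\mathsf m_2,\dots$ list the monomials, viewed as functions on $S^{d-1}$ or on $[-1,1]$. A *random perturbation* of a smooth function $f_0$ is
$$f=f_0+\sum_j\omega_j\mathsf m_j .$$
Here the $\omega_j$ are independent, have densities, and satisfy $|\omega_j|<\gamma_j$, where $\sum_j\gamma_j\|\mathsf m_j\|_{C^n}<\infty$ for all $n$. We take the $\gamma_j$ small enough to preserve any positivity or curvature assumption. They may be arbitrarily small. If $f_0$ is real-analytic and the $\gamma_j$ decay fast enough, then $f$ is real-analytic.

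A sequence $\lambda_1\le\lambda_2\le\cdots$ has *Poisson statistics of density $c$* if both of the following hold.

* For $E$ uniform in $[0,L]$, the process $\sum_j\delta_{\lambda_j-E}$ converges in law to the Poisson process of intensity $c$ as $L\to\infty$.
* For all $s>0$, $\ \frac1N\#\{j\le N:\lambda_{j+1}-\lambda_j>s\}\to e^{-cs}$.

We also need a version that records directions. Let $\mathcal P$ be a translate of a lattice of covolume one. Let $f>0$ be smooth on an open set $\mathcal O\subset S^{d-1}$, and put $F(p)=|p|^df(\hat p)$. Define
$$x_E(p)=(F(p)-E,\hat p),\qquad \Pi_E=\sum_{p\in\mathcal P\setminus0,\ \hat p\in\mathcal O}\delta_{x_E(p)},\qquad \mu=\frac{\mathrm d\xi\,\mathrm d\theta}{d\,f(\theta)} .$$
The map $x_E$ carries Lebesgue measure to $\mu$ on $\{\xi>-E\}$. We call $(F,\mathcal P)$ *Poissonian* if, for $E$ uniform in $[0,L]$, $\Pi_E$ converges in law to the Poisson process of intensity $\mu$ on $\mathbb R\times\mathcal O$.

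**Theorem 1 (Berry–Tabor).**

(a) *Fix $\mathcal P$, and let $f$ be a random perturbation of any smooth $f_0>0$ on $S^{d-1}$. Almost surely $(F,\mathcal P)$ is Poissonian, and the spectrum $\{F(p):p\in\mathcal P\}$ of $F(D_x)$ has Poisson statistics of density $\operatorname{vol}\{F\le1\}$.*

(b) *Consider on $S^2$ the metric*
$$h(\cos u)^2\,\mathrm du^2+\sin^2u\,\mathrm d\varphi^2,\qquad h(z)=1+(1-z^2)q(z)>0,$$
*where $q$ is a random perturbation of any smooth $q_0$ on $[-1,1]$. Almost surely, the Laplace eigenvalues of angular momentum $m\ge1$ have Poisson statistics of density $\mathrm{Area}/8\pi$.*

A surface of revolution is *simple* if its radius has a single critical point, which is nondegenerate. Up to scale, every such surface has the form in (b) [Ze, Prop. 1.3.5]. The restriction $m\ge1$ removes the exact symmetry $m\leftrightarrow-m$. The levels with $m=0$ have density zero.

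### 1.3 Transport

A *dispersion relation* is a function $\varepsilon$ on $\mathbb R^d$ that is positively homogeneous of degree two, is smooth and positive off the origin, and has level sets of nonvanishing Gaussian curvature. Put $v=\nabla\varepsilon$ and $\sigma_E=\delta(\varepsilon(y)-E)\,\mathrm dy$.

Let $\Lambda$ be a lattice of covolume one, and let $W\ne0$ be a real Schwartz function of any size. Set
$$\mathcal H_r=\varepsilon(rD_x)+\sum_{n\in\Lambda}W\Big(\frac{x-n}r\Big),\qquad U_r(t)=\mathrm e(-tr^{-d}\mathcal H_r).$$
Let $\mathrm{Op}_r(a)$ be the Weyl quantisation of $r^{d^2/2}a(r^{d-1}x,ry)$, and define
$$I_r(t)=\big\langle \mathrm{Op}_r(b),\,U_r(t)\,\mathrm{Op}_r(a)\,U_r(t)^*\big\rangle_{\rm HS}.$$
For $\varepsilon=|y|^2/2$, this is the quantity analysed in [GM2].

Write $\tilde a(\eta,y)$ for the Fourier transform of $a$ in $x$. We take $\tilde a,\tilde b\in C_c^\infty(\mathbb R^d\times(\mathbb R^d\setminus0))$. We call $\mathcal L(t)$ a *Boltzmann–Grad limit* if, along some sequence $r\to0$, we have $I_r(t)\to\langle b,\mathcal L(t)a\rangle$ for all such $a,b$ and all $t\ge0$. Since $|I_r(t)|\le\|a\|_2\|b\|_2$, convergence then extends to all $a,b\in L^2$.

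Let $\phi_y(x)=|W(x)|^{1/2}\mathrm e(y\cdot x)$ and $P_y=|\phi_y\rangle\langle\phi_y|$. Let $J$ be multiplication by $\operatorname{sgn}W$, with $\operatorname{sgn}0=1$. For $E>0$ put
$$B_E=\lim_{\gamma\downarrow0}\int\frac{P_y\,\mathrm dy}{\varepsilon(y)-E-i\gamma},\qquad\text{so that}\qquad \operatorname{Im}B_E=\pi\int P_y\,\sigma_E(\mathrm dy)\neq0 .$$
This operator is compact. The limit exists in norm, locally uniformly in $E$, because $\int P_y\,\mathrm d\sigma_E$ is smooth in $E$.

By the boundary form of the analytic Fredholm theorem [Ya, §1.8], $J+B_E$ is invertible for almost every $E$. We call these energies *regular*. On a regular energy shell, the usual $T$-matrix and total collision rate are
$$T(y,y')=\langle\phi_y,(J+B_E)^{-1}\phi_{y'}\rangle,\qquad \Sigma(y)=-4\pi\operatorname{Im}T(y,y).$$

For $y_1,\dots,y_k$ on this shell, define
$$g_\ell(u)=\sum\ \prod_{s=1}^n\big(-2\pi iT(y_{i_{s-1}},y_{i_s})\big)\prod_{i=1}^k\frac{u_i^{n_i-1}}{(n_i-1)!}.$$
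The sum is over paths $\ell=i_0,\dots,i_n=1$ with $n\geq 0$ and $i_{s-1}\ne i_s$ that visit every vertex of $\{1,\dots,k\}$. The number of visits to $i$ is $n_i$.

The *Griffin–Marklof law* of the displacement $X_t$ and momentum $Y_t$, started from momentum $y_1=y$, is
$$\mathbb E_y\Psi(X_t,Y_t)=\sum_{k\ge1}\sum_{\ell=1}^k\frac1{(k-1)!}\int\Psi\Big(\sum_i u_iv(y_i),y_\ell\Big)|g_\ell(u)|^2e^{-\sum_i u_i\Sigma(y_i)}\delta\Big(t-\sum_i u_i\Big)\mathrm du\prod_{i=2}^k\sigma_E(\mathrm dy_i),\tag{1}$$
where $u\in\mathbb R_{\ge0}^k$. After symmetrisation, this is the collision series of [GM2, §1 and Appendix A.4].

**Theorem 2 (the limit).** *Suppose that $(\varepsilon^{d/2},\Lambda^*+\alpha)$ is Poissonian for almost every $\alpha$. Then for every $W$ and every $t\ge0$,*
$$\lim_{r\to0}I_r(t)=\iint a(x,y)\,\mathbb E_y\overline{b(x+X_t,Y_t)}\,\mathrm dx\,\mathrm dy .$$
*For each $\Lambda$, the hypothesis holds almost surely when $\varepsilon(y)=|y|^2f(\hat y)^{2/d}$ and $f$ is a random perturbation of the corresponding function for any dispersion relation, for example $|y|^2/2$.*

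The next two theorems need no genericity. They include the case $\varepsilon=|y|^2/2$.

**Theorem 3 (ballistic motion).** *For every $y$ of regular energy, (1) is a probability law. As $t\to\infty$, $X_t/t$ converges in law to a bounded random vector $V$ with $\mathbb P(V=0)=0$. In particular, $\mathbb E_y|X_t|^2\sim ct^2$ with $c>0$.*

**Theorem 4 (failure of the Boltzmann equation).** *For all $\varepsilon$, $\Lambda$ and $W$, every sequence $r\to0$ has a subsequence along which a Boltzmann–Grad limit exists. No such limit is the solution operator of an equation*
$$(\partial_t+v\cdot\nabla_x)\rho(y)=\int\big[k(y,y')\rho(y')-k(y',y)\rho(y)\big]\,\sigma_{\varepsilon(y)}(\mathrm dy'),$$
*where $k\ge0$ is bounded on each shell and is not almost everywhere zero.*

Theorem 4 is a quantum counterpart of Golse's theorem [Go] for the classical periodic Lorentz gas.

**What is not proved.** Theorem 1 is an almost-sure statement. It gives no explicit example, and it does not settle the conjecture for flat tori. For exactly $\varepsilon=|y|^2/2$, Theorem 2 therefore remains conditional on that conjecture.

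**Method.** For a smooth Hamiltonian, many levels with nearly equal directions are strongly dependent, and this obstructs the method of moments. We show that it is enough to control clusters of at most two levels. The use of a variance bound and Borel–Cantelli follows Major and Sarnak. For transport, we replace the perturbation series by the Birman–Schwinger and Krein resolvent formulas.

## 2. A criterion for Poisson statistics

Let $L$ run through $\mathbb L=\{e^{\sqrt j}:j\in\mathbb N\}$, and put
$$R=L^{1/d},\qquad\delta=(\log L)^{-4}.$$
Then $\sum_{L\in\mathbb L}\delta<\infty$, and ratios of consecutive elements of $\mathbb L$ tend to $1$.

Fix a smooth function $\mathsf s:[0,\infty)\to[0,1]$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For a tuple of points $(\xi_i,\theta_i)$, put $\mathsf s_\delta=\prod_{i<j}\mathsf s(|\theta_i-\theta_j|/\delta)$.

Let $M_{k,L}$ be the $k$-th factorial moment measure of $\Pi_E$, with $E$ uniform in $[L,2L]$. Consider two properties as $L\to\infty$ in $\mathbb L$.

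* **(A$_k$)** $\mathsf s_\delta M_{k,L}\to\mu^{\otimes k}$ vaguely.
* **(B$_k$)** For every compact $\mathcal K\subset\mathbb R\times\mathcal O$ and every $\eta>0$,
$$M_{k+1,L}\big\{x\in\mathcal K^{k+1}:\ \theta_1,\dots,\theta_k\text{ are }\eta\text{-separated},\ |\theta_{k+1}-\theta_1|\le2\delta\big\}\to0 .$$

**Lemma 5.** *If (A$_k$) and (B$_k$) hold for all $k$, then $(F,\mathcal P)$ is Poissonian.*

*Proof.* Property (A$_1$) gives tightness. Let $\Pi$ be a limit point, with factorial moment measures $M_k$. Properties (A$_2$) and (B$_1$) give $M_{2,L}\to\mu^{\otimes2}$, so $M_2\le\mu^{\otimes2}$ by Fatou's lemma. Hence, almost surely, distinct points of $\Pi$ have distinct directions.

Let $\varphi\ge0$ be continuous and supported on tuples in $\mathcal K^k$ with $\eta$-separated directions. Let $Z$ be the sum of $\varphi$ over $k$-tuples of points of $\Pi_E$, and let $N=\Pi_E(\mathcal K)$.

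The mean of $ZN$ is bounded in $L$. To see this, distinguish three cases for the extra point counted by $N$.

* It is one of the $k$ points. This contribution is bounded by (A$_k$).
* It is another point, with direction within $2\delta$ of one of theirs. Use (B$_k$).
* Its direction is more than $2\delta$ from all of theirs. Use (A$_{k+1}$).

Since $Z\ll N^k$, the mean of $Z^{1+1/k}$ is bounded. So $Z$ is uniformly integrable, and (A$_k$) gives $\int\varphi\,\mathrm dM_k=\int\varphi\,\mathrm d\mu^{\otimes k}$. Neither measure charges tuples with a repeated direction. Thus $M_k=\mu^{\otimes k}$ for all $k$, which characterises the Poisson process [LP, Ch. 4].

Since consecutive elements of $\mathbb L$ have ratio tending to $1$, convergence holds along all real $L$. A dyadic decomposition gives convergence for $[0,L]$. ∎

Now let $f_\omega(\theta)>0$ be smooth on $U\times\mathcal O$, where $U\subset\mathbb R^N$ is open. Call this family *ample of degree $D$* if there is a linear map $Q\mapsto X_Q\in\mathbb R^N$, defined on polynomials of degree at most $D$, such that
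$$X_Q\cdot\nabla_\omega f_\omega=w_\omega\cdot(Q\circ\iota_\omega).$$
Here $w_\omega$ is nowhere zero, $\iota_\omega$ is an injective immersion of $\mathcal O$ into a Euclidean space, and both are smooth in $(\omega,\theta)$.

**Proposition 6.** *If the family is ample of degree $8k$, then (A$_k$) and (B$_k$) hold for Lebesgue-almost every $\omega\in U$.*

*Proof.* Fix a probability density $\chi\in C_c^\infty(U)$, with expectation $\mathbb E$. Fix a compact set $\mathcal K\subset\mathbb R\times\mathcal O$. All directions below lie in its projection. Implied constants and the exponent $A$ are independent of $L$ and of the separation parameters.

**Step 1: joint densities.** Consider $n\le2k$ clusters of directions, at mutual distance at least $\tau\le1$. Each cluster is one point $\theta_i$ or two distinct points $\theta_i,\theta_i'$. Let $\Theta(\omega)$ list the values $f_\omega(\theta_i)$ and, for the double clusters, the quotients
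$$\frac{f_\omega(\theta_i')-f_\omega(\theta_i)}{|\theta_i'-\theta_i|}.$$
We claim that the image of $\chi\,\mathrm d\omega$ under $\Theta$ has a density $\rho(\theta;s)\ll\tau^{-A}$. If all clusters are single points, the first derivatives of $\rho$ in $(\theta,s)$ obey the same bound.

Fix $\omega$, and write $z_i=\iota_\omega(\theta_i)$ and $z_i'=\iota_\omega(\theta_i')$. The maps $\iota_\omega$ are uniformly bi-Lipschitz on our compact sets. Use the polynomials
$$Q_i(z)=\prod_{j\ne i}|z-z_j|^2|z-z_j'|^2,\qquad Q_i'(z)=Q_i(z)\,\frac{(z-z_i)\cdot(z_i'-z_i)}{|z_i'-z_i|},$$
omitting the primed objects for single clusters.

The corresponding variations of $f$ vanish on all other clusters. The variation given by $Q_i'$ also vanishes at $\theta_i$. In these directions, $\mathrm d\Theta$ is therefore block diagonal with triangular blocks. Its entries are bounded, and its diagonal entries have modulus $\gg\tau^{4n}$. So $\mathrm d\Theta$ has a right inverse of norm $\ll\tau^{-8n}$.

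All $\omega$-derivatives of $\Theta$ are uniformly bounded. Hence the columns of $\mathrm d\Theta^{\mathsf T}(\mathrm d\Theta\,\mathrm d\Theta^{\mathsf T})^{-1}$ are vector fields dual to the components of $\Theta$, and their derivatives are bounded by powers of $1/\tau$. Integrating by parts along them gives, for every $M$,
$$\Big|\int e^{i\zeta\cdot\Theta}\chi\,\mathrm d\omega\Big|\ll_M\tau^{-A_M}(1+|\zeta|)^{-M}.$$
For single clusters, the same argument applies after differentiating in $\theta$. Fourier inversion proves the claim.

**Step 2: separated tuples.** Let $\Psi$ be supported on tuples in $\mathcal K^n$ with $\tau$-separated directions, and suppose $\|\Psi\|_{C^1}\ll1/\tau$. For any $E_1,\dots,E_n\in[L,2L]$,
$$\mathbb E\sum_{p_1,\dots,p_n}\Psi\big(x_{E_1}(p_1),\dots,x_{E_n}(p_n)\big)=\mathbb E\int\Psi\,\mathrm d\mu_\omega^{\otimes n}+O(\tau^{-A}/R).\tag{2}$$
Indeed, the expectation of one term is $L^{-n}G(p/R)$, where
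$$G(y)=\prod_i|y_i|^{-d}\int\Psi(\xi,\hat y)\,\rho\Big(\hat y;\Big(\frac{E_i+\xi_i}{L|y_i|^d}\Big)_i\Big)\,\mathrm d\xi .$$
This function is supported where $|y_i|\asymp1$, and its Lipschitz constant is $O(\tau^{-A})$. Replacing the Riemann sum by the integral gives (2). Steps 1 and 2 hold equally with $\chi$ multiplied by a smooth function of $\omega$.

**Step 3: close pairs.** Let $E,E'\in[L,2L]$ and $\kappa=(E'/E)^{1/d}$. Suppose that $x_E(p),x_{E'}(p')\in\mathcal K$ for some $\omega\in\operatorname{supp}\chi$. Homogeneity gives $|p'|/(\kappa|p|)=1+O(|\hat p-\hat p'|+1/L)$, and hence
$$R^{d-1}|p'-\kappa p|\ll1+L|\hat p-\hat p'|.\tag{3}$$

Take lattice points forming $n\le2k$ clusters, whose directions are at mutual distance at least $\tau$. Each cluster is either a single point, tested at $E$ or $E'$, or a pair $(p,p')$, tested at $(E,E')$. Then
$$\mathbb P(\text{all the points fall in }\mathcal K)\ll\tau^{-A}L^{-n}\prod_{\rm pairs}\big(1+R^{d-1}|p'-\kappa p|\big)^{-1}.\tag{4}$$
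To prove this, note that each value of $f_\omega$ is confined to a fixed interval of length $O(1/L)$. Each difference quotient is therefore confined to an interval of length $O(1/(L|\hat p-\hat p'|))$. Discard $p'$ whenever $L|\hat p-\hat p'|\le1$. Then apply Step 1 and (3).

For $1/R\le\tau'\le1$ we also have
$$\sum_{p'\in\mathcal P,\ |p'-\kappa p|\ll R\tau'}\big(1+R^{d-1}|p'-\kappa p|\big)^{-1}\ll\tau'+\big(1+R\operatorname{dist}(\kappa p,\mathcal P)\big)^{-1}.\tag{5}$$
The points at distance at least $1$ from $\kappa p$ contribute $O(\tau'^{\,d-1})$, and there are $O(1)$ others. If $\kappa=1$ and $p'=p$ is excluded, the last term can be dropped.

The average of that last term over $E'\in[L,2L]$ is $O(R^{-1/2})$. Indeed, $\kappa p$ traverses a segment of length $\asymp R$, at a speed that is constant up to bounded factors. Only a fraction $O(R^{-1/2})$ of this segment lies within $R^{-1/2}$ of $\mathcal P$.

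**Step 4: proof of (B$_k$).** Apply (4) with $E'=E$, separation $\eta/2$ and one pair. Sum over $p'\ne p_1$ using (3) and (5). Then sum over the $O(L^k)$ choices of $p_1,\dots,p_k$. The quantity in (B$_k$) has expectation $O_\eta(\delta)$. This is summable over $\mathbb L$, so the quantity tends to zero almost surely.

**Step 5: proof of (A$_k$).** Let $\varphi\ge0$ be smooth and supported in $\mathcal K^k$. Put
$$Z=\int\varphi\,\mathsf s_\delta\,\mathrm dM_{k,L},\qquad m(\omega)=\int\varphi\,\mathrm d\mu_\omega^{\otimes k}.$$
Formula (2), with weight $\chi m$, gives $\mathbb E(mZ)=\mathbb Em^2+O(\delta)$.

Write $Z^2$ as an average over $E,E'$ of a sum over two $\delta$-separated tuples $(p_i)$ and $(p_j')$. Let $1/R\le\tau\le\delta/8$, and insert $1=\mathsf s_\tau+(1-\mathsf s_\tau)$, where $\mathsf s_\tau$ involves all $2k$ directions. By (2), the first part has expectation at most $\mathbb Em^2+O(\tau^{-A}/R)$.

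In the second part, pair $p_i$ with $p_j'$ whenever $|\hat p_i-\hat p_j'|\le\delta/4$. Each point has at most one partner, and the resulting clusters are $\delta/4$-separated. At least one pair has angular distance at most $2\tau$.

There are $O(1)$ pairing patterns. For each, apply (4). Sum over partners using (5), with $\tau'=\tau$ for the distinguished pair and $\tau'=1$ for the others. Then average over $E'$ and sum over the $O(L^n)$ choices of the remaining points. The result is $O(\delta^{-A}(\tau+R^{-1/2}))$.

Choose $\tau=\delta^{A+1}/8$. Since $\delta$ is a negative power of $\log L$, all errors are $O(\delta)$. Thus $\mathbb E(Z-m)^2\ll\delta$, and $Z\to m$ almost surely along $\mathbb L$.

Countably many choices of $\chi,\mathcal K,\eta,\varphi$ suffice to finish the proof. ∎

## 3. Proof of Theorem 1

**(a)** Fix $k$. Choose $N$ so that $\mathsf m_1,\dots,\mathsf m_N$ include all monomials of degree at most $8k$, and freeze the $\omega_j$ with $j>N$. The remaining family is ample, with $w=1$ and $\iota$ the inclusion of the sphere. By Proposition 6 and Fubini's theorem, almost surely (A$_k$) and (B$_k$) hold for every $k$. Lemma 5 shows that $(F,\mathcal P)$ is Poissonian. Forgetting directions gives the Poisson limit for the levels.

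For the gaps, use Weyl's law $\#\{\lambda_j\le L\}\sim cL$. The probability that $[E,E+s]$ contains no level is
$$\frac1L\sum_{\lambda_j\le L}(\lambda_{j+1}-\lambda_j-s)_++o(1),$$
and it tends to $e^{-cs}$. The sums are convex in $s$, so their right derivatives tend to $-ce^{-cs}$. This is the gap law.

**(b)** For $0<\nu<1$, define the action
$$\Gamma(\nu)=\nu+\frac1\pi\int_{\sin u\ge\nu}h(\cos u)\sqrt{1-\frac{\nu^2}{\sin^2u}}\,\mathrm du=1+\frac1\pi\int_{z^2\le1-\nu^2}q(z)\sqrt{1-\nu^2-z^2}\,\mathrm dz .$$
We have $\Gamma(0)>0$, $\Gamma(1)=1$ and
$$\Gamma-\nu\Gamma'=\frac1\pi\int_{\sin u\ge\nu}h(\cos u)\Big(1-\frac{\nu^2}{\sin^2u}\Big)^{-1/2}\mathrm du>0 .$$
So $\nu$ is a smooth coordinate on the set $\mathcal O$ of directions in the cone $0<p_1<p_2$. The equation $F(\nu,\Gamma(\nu))=1$ defines a function $F=|p|^2f(\hat p)$ on this cone.

We use a theorem of Colin de Verdière [CdV, §6]; see also [Bl, Ze]. On a smooth simple surface of revolution, the eigenvalues of angular momentum $m\ge1$ are
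$$\lambda_{m,l}=F(p)+F_0(\hat p)+O(|p|^{-1}),\qquad p=(m,l+\tfrac12),\quad l\ge m,\tag{6}$$
where $F_0$ is continuous on $\overline{\mathcal O}$.

Put $\iota=1-\nu^2$. Varying $q$ in the direction $z^{2j}$ gives $\dot\Gamma=\beta_j\iota^{j+1}$ with a constant $\beta_j>0$. Euler's identity gives $\partial_2F=2/(\Gamma-\nu\Gamma')$ on $\{F=1\}$. Hence
$$\dot f=-\frac{2f\iota}{\Gamma-\nu\Gamma'}\,\beta_j\,\iota^j .$$
Thus finitely many coefficients give an ample family of any prescribed degree. As in (a), the pair $(F,\mathbb Z^2+(0,\frac12))$ is almost surely Poissonian on $\mathcal O$.

The map $(\xi,\theta)\mapsto(\xi+F_0(\theta),\theta)$ preserves $\mu$, and the error in (6) tends to zero. Directions within $\eta$ of $\partial\mathcal O$ contribute $O(\eta)+o(1)$ to the mean number of levels in a fixed window. The eigenvalues therefore have a Poisson limit, of density
$$\int_0^1(\Gamma(\nu)-\nu)\,\mathrm d\nu=\frac14\int_{-1}^1h(z)\,\mathrm dz=\frac{\rm Area}{8\pi}.$$
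The gap law follows as before. ∎

## 4. The limiting Hamiltonian

From now on, $K$ runs through the powers of $2$. Fix a regular energy $E$. A *configuration* is a locally finite family $\Pi=\{(\xi_j,y_j)\}$ in $\mathbb R\times\{\varepsilon=E\}$, with repetitions allowed. On $\ell^2(\Pi)$, put
$$\Xi=\operatorname{diag}(\xi_j),\qquad G(\zeta)e_j=\frac{\phi_{y_j}}{\xi_j-\zeta}.$$
Functions of $y$ act diagonally on this space.

Call $\Pi$ *balanced* if $G(\zeta)$ is bounded for nonreal $\zeta$ and there are compact operators $M(\zeta)$, $\zeta\notin\mathbb R$, with
$$M(\zeta)-M(\zeta')=(\zeta-\zeta')G(\zeta)G(\bar\zeta')^*,\qquad M(\bar\zeta)=M(\zeta)^*,\qquad \lim_{K\to\infty}M(iK)=B_E.\tag{7}$$
These conditions determine $M$. It is a renormalisation of the sum $\sum_jP_{y_j}/(\xi_j-\zeta)$. Since $\operatorname{Im}M(iK)=KG(iK)G(iK)^*$, we have
$$\|G(\pm iK)\|^2=O(1/K).\tag{8}$$
It follows that $\|G(\zeta)\mathbf 1_{|\Xi|>K}\|\to0$, so $G(\zeta)$ is compact. A balanced configuration is infinite, because $\operatorname{Im}B_E\ne0$.

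**Lemma 7.** *If $\Pi$ is balanced, then*
$$\mathcal R(\zeta)=(\Xi-\zeta)^{-1}-G(\bar\zeta)^*(J+M(\zeta))^{-1}G(\zeta)\tag{9}$$
*is compact, and is the resolvent of a self-adjoint operator $H(\Pi)$. If $s=(s_j)$ is bounded and real, then $\Pi^s=\{(\xi_j+s_j,y_j)\}$ is balanced and $H(\Pi^s)=H(\Pi)+s$.*

*Proof.* Suppose $(J+M(\zeta))c=0$. Pairing with $c$ and taking imaginary parts gives $G(\zeta)^*c=0$. So $c$ is orthogonal to every $\phi_{y_j}$, and $M(\zeta')c$ is independent of $\zeta'$. Hence $(J+B_E)c=0$, and $c=0$. By the Fredholm alternative, (9) is well defined.

The identities (7) give $\mathcal R(\zeta)^*=\mathcal R(\bar\zeta)$ and the resolvent identity, by direct multiplication. By (8), $-iK\mathcal R(iK)e_j\to e_j$. So the common range of the operators $\mathcal R(\zeta)$ is dense, and their kernel is trivial. They therefore form the resolvent of a self-adjoint operator. Both terms in (9) are compact.

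Use primes for the objects attached to $\Pi^s$. By (8), the function $M'(\zeta)=M(\zeta)-G'(\zeta)sG(\bar\zeta)^*$ satisfies (7). Let $\psi=\mathcal R(\zeta)g$ and $c=(J+M)^{-1}Gg$. Since $G=G'(1+s(\Xi-\zeta)^{-1})$, we get
$$G'(g+s\psi)=Gg+(M'-M)c=(J+M')c .$$
Substitution in (9) gives $\mathcal R'(\zeta)(g+s\psi)=\psi$. Thus $H(\Pi)+s\subset H(\Pi^s)$. Both operators are self-adjoint, so they are equal. ∎

## 5. Passage to the limit

### 5.1 Bloch decomposition

For $\alpha\in\mathbb R^d/\Lambda^*$ and $p\in\Lambda^*+\alpha$, put
$$\xi_p=r^{-d}(\varepsilon(rp)-E),\qquad \Pi^r=\sum_p\delta_{(\xi_p,rp)},\qquad M_r(\zeta)=\sum_p\frac{P_{rp}}{\xi_p-\zeta}.$$
Define $\Phi e_p=\phi_{rp}$ on $\ell^2(\Lambda^*+\alpha)$. The sum $\sum_{n\in\Lambda}|W((x-n)/r)|$ is bounded uniformly in $x$ and $r\le1$. Parseval's identity therefore gives $\|\Phi\|^2\ll r^{-d}$. Equivalently,
$$\Big\|r^d\sum_ph(rp)P_{rp}\Big\|\ll\|h\|_\infty\quad\text{for all bounded }h.\tag{10}$$

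In each Bloch fibre, $r^{-d}$ times the potential has matrix $\hat W(r(p-p'))$, which is $\Phi^*J\Phi$. After subtracting $r^{-d}E$, the fibres of $r^{-d}\mathcal H_r$ at $\alpha\pm r^{d-1}\eta/2$ are therefore
$$H_r^\pm=\operatorname{diag}(\xi_p+s_p^\pm)+\Phi^*J\Phi,\qquad s_p^\pm=r^{-d}\big(\varepsilon(rp\pm r^d\eta/2)-\varepsilon(rp)\big).$$

The momentum kernel of $\mathrm{Op}_r(a)$ at $(p+r^{d-1}\eta/2,\ p-r^{d-1}\eta/2)$ is $r^{d-d^2/2}\tilde a(\eta,rp)$. Since $\eta$ is bounded on the supports of $\tilde a$ and $\tilde b$, for small $r$ only equal momentum transfers on the two sides contribute to $I_r$. Hence
$$I_r(t)=\int \mathrm d\eta\ r^d\,\mathbb E_\alpha\sum_p\tilde a(\eta,rp)\big\langle \mathrm e(-tH_r^-)e_p,\ \overline{\tilde b(\eta,\cdot)}\,\mathrm e(-tH_r^+)e_p\big\rangle,$$
where $\alpha$ is uniform and $\tilde b(\eta,\cdot)$ is the diagonal operator with entries $\tilde b(\eta,rp)$.

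Fix $\chi\in C_c(\mathbb R)$ with $\chi\ge0$ and $\int\chi=1$. Inserting $r^d=\int\chi(\xi_p)\,\mathrm dE$ gives
$$I_r(t)=\iint\mathbb E_\alpha\mathcal F_r\,\mathrm dE\,\mathrm d\eta,\qquad \mathcal F_r=\sum_p\chi(\xi_p)\tilde a(\eta,rp)\big\langle \mathrm e(-tH_r^-)e_p,\ \overline{\tilde b(\eta,\cdot)}\,\mathrm e(-tH_r^+)e_p\big\rangle.\tag{11}$$
Only energies in a fixed compact subset of $(0,\infty)$ contribute.

### 5.2 Distant levels

**Lemma 8.** *Let $I\subset(0,\infty)$ be compact. For every $K\ge1$,*
$$\limsup_{r\to0}\sup_{E\in I}\mathbb E_\alpha\|M_r(iK)-B_E\|^2\le\frac{C_I}K,\qquad\limsup_{r\to0}\sup_{E\in I}\mathbb E_\alpha\big(\#\{p:|\xi_p|\le K\}\big)^2<\infty .$$

*Proof.* With $z=E+ir^dK$, we have $M_r(iK)=r^d\sum_pP_{rp}/(\varepsilon(rp)-z)$. Choose $0\le\psi\in C_c^\infty(\mathbb R^d\setminus0)$ equal to $1$ near $\varepsilon^{-1}(I)$.

The functions $(1-\psi)/(\varepsilon-z)$ form a precompact family in $C_0(\mathbb R^d)$. By (10) and Riemann summation, their contribution converges in norm to the corresponding integral, uniformly in $\alpha$ and $E$.

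The remaining part is a Hilbert–Schmidt-valued function of $\alpha$. Its Fourier coefficient at $n\in\Lambda$ is $c(n/r)$, where
$$c(x)=\int\frac{\psi(y)P_y}{\varepsilon(y)-z}\,\mathrm e(-x\cdot y)\,\mathrm dy .$$
The coefficient $c(0)$ and the first part together converge to $B_E$.

Write $y=u\vartheta$ with $\varepsilon(\vartheta)=1$. For $|x|\ge1$, stationary phase in $\vartheta$ gives
$$c(x)=|x|^{-(d-1)/2}\sum_\pm\int\frac{A_\pm(x,u)}{u-\sqrt z}\,\mathrm e(-uh_\pm(x))\,\mathrm du .$$
Here $h_\pm(x)$ are the maximum and minimum of $x\cdot\vartheta$, so $|h_\pm(x)|\asymp|x|$. The amplitudes $A_\pm(x,\cdot)$ have fixed compact support, and their derivatives are uniformly bounded in Hilbert–Schmidt norm.

The Fourier transform of $(u-\sqrt z)^{-1}$ at $s$ is bounded by $2\pi e^{-2\pi|s|\operatorname{Im}\sqrt z}$. Convolving with the rapidly decreasing transforms of $A_\pm$ gives, for $r^dK\le1$,
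$$\|c(x)\|_{\rm HS}\ll|x|^{-(d-1)/2}(1+r^dK|x|)^{-1}.$$
By Parseval's identity, the variance in $\alpha$ is
$$\ll\sum_{n\in\Lambda\setminus0}\frac{(r/|n|)^{d-1}}{(1+r^{d-1}K|n|)^2}\ll r^{d-1}\int_0^\infty\frac{\mathrm ds}{(1+r^{d-1}Ks)^2}=\frac1K .$$
This proves the first estimate.

For the second, repeat the computation with $P_y$ replaced by $1$ and take imaginary parts. This bounds the second moment of $\sum_p\psi(rp)K/(\xi_p^2+K^2)$. For small $r$, that sum is at least $\#\{|\xi_p|\le K\}/2K$. ∎

**Lemma 9.** *Consider a deterministic sequence $(r,E_r,\alpha_r)$ with $r\to0$ and $E_r\to E$, where $E$ is regular. Suppose that $\Pi^r\to\Pi$ vaguely and*
$$\lim_{K\to\infty}\limsup_{r\to0}\|M_r(iK)-B_E\|=0 .$$
*Then $\Pi$ is balanced. With a suitable labelling of the points by $\mathbb N$, we have $H_r^\pm\to H(\Pi)\pm\frac12\eta\cdot v$ in the strong resolvent sense.*

*Proof.* For large $K$ and then small $r$,
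$$\Big\|\sum_{|\xi_p|>K}\frac{P_{rp}}{\xi_p^2}\Big\|\le\frac2K\|\operatorname{Im}M_r(iK)\|\ll\frac1K.\tag{12}$$
Therefore $\sum_ph(\xi_p)P_{rp}\to\sum_jh(\xi_j)P_{y_j}$ in norm, for every continuous $h$ with $h(\xi)=O((1+\xi^2)^{-1})$.

In particular, $M_r(\zeta)-M_r(iK)$ converges for each $K$. The hypothesis then shows that $M_r(\zeta)$ is a Cauchy sequence. Its limit satisfies (7), so $\Pi$ is balanced.

Label the points so that in each bounded window they converge to the points of $\Pi$ with the same labels. Then the diagonal resolvents converge in norm. By (12), so do the operators $G(\zeta)$. When $\eta=0$, the resolvent of $H_r^\pm$ is given by (9) with $M_r$ in place of $M$, so it converges in norm.

For general $\eta$, split $s^\pm$ into two parts. Absorb the part supported on $\varepsilon(rp)>2E$ into the $\xi_p$. This does not change the vague limit, and by (10) it changes $M_r(iK)$ by $o(1)$. The preceding argument therefore still applies. The other part is uniformly bounded and converges strongly to $\pm\frac12\eta\cdot v$. Adding it preserves strong resolvent convergence. ∎

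Give $E$ the density $e^{-E}$ on $(0,\infty)$, independently of $\alpha$. By Lemma 8, the laws of $(E,\Pi^r)$ are tight as $r\to0$.

**Proposition 10.** *Suppose that $(E,\Pi^r)$ converges in law to $(E,\Pi)$ along a sequence $r\to0$. Then $\Pi$ is almost surely balanced. Along this sequence,*
$$I_r(t)\to\iint\mathbb E\Big[\sum_j\chi(\xi_j)\tilde a(\eta,y_j)\big\langle U^-e_j,\overline{\tilde b(\eta,\cdot)}\,U^+e_j\big\rangle\,\Big|\,E\Big]\mathrm dE\,\mathrm d\eta,\tag{13}$$
*where $U^\pm=\mathrm e\big(-t(H(\Pi)\pm\frac12\eta\cdot v)\big)$.*

*Proof.* It suffices to prove this along a further subsequence. We may therefore assume that the variables $\|M_r(iK)-B_E\|$ converge in law, jointly with $(E,\Pi^r)$, to limits $\Delta_K$. By Lemma 8 and Fatou's lemma, $\sum_K\Delta_K^2<\infty$ almost surely.

By the extended Skorokhod coupling [Ka, Ch. 6], we can realise the pairs $(E_r,\alpha_r)$ on one probability space so that all these convergences hold almost surely. Lemma 9 then applies almost surely. It gives strong convergence of the propagators, and hence convergence of $\mathcal F_r$.

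Finally, $|\mathcal F_r|\ll\#\{p:\xi_p\in\operatorname{supp}\chi\}$. By Lemma 8, the second moment of this count is bounded. So we may pass to the limit in (11). ∎

### 5.3 Proof of Theorem 4

Tightness and Proposition 10 give the subsequential limits.

The form (13) is an integral over $\eta$ of forms in the momentum variable. These forms are continuous in $\eta$, so $\mathcal L(t)$ determines the one at $\eta=0$. That form is integration against the joint measure of initial and final momentum,
$$\mathfrak m_t=\int\mathbb E\Big[\sum_{i,j}\chi(\xi_j)\,|\langle e_i,\mathrm e(-tH)e_j\rangle|^2\,\delta_{(y_j,y_i)}\,\Big|\,E\Big]\mathrm dE,\qquad H=H(\Pi).$$
Its first marginal is independent of $t$. Since $\mathcal L(0)$ is the identity, this marginal is Lebesgue measure.

Let $S$ be a bounded set of positive measure, and keep only the terms $i=j$. By Lemma 7, $H$ has discrete spectrum. Let $Q_\lambda$ be its spectral projections. Then
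$$\liminf_{t_0\to\infty}\frac1{t_0}\int_0^{t_0}\mathfrak m_t\{(y,y):y\in S\}\,\mathrm dt\ \ge\int\mathbb E\Big[\sum_j\chi(\xi_j)\mathbf 1_S(y_j)\sum_\lambda\|Q_\lambda e_j\|^4\,\Big|\,E\Big]\mathrm dE>0 .$$

For a linear Boltzmann equation, the corresponding forms are also continuous in $\eta$. Since $\sigma_E$ has no atoms, the corresponding mass on the diagonal is $\int_Se^{-t\nu(y)}\,\mathrm dy$, where $\nu$ is the total collision rate. Choose $S\subset\{\nu>0\}$. Then this mass tends to zero, so the two evolutions differ. ∎

## 6. The Poisson case

Fix a regular energy $E$, and let $\Pi$ be a Poisson process of intensity $\mu_E=\mathrm d\xi\,\sigma_E(\mathrm dy)$. For $\operatorname{Im}\zeta>0$, set
$$M(\zeta)=B_E+\int\frac{P_y}{\xi-\zeta}\,\mathrm d(\Pi-\mu_E).$$
The compensated integral has mean square Hilbert–Schmidt norm $C/\operatorname{Im}\zeta$. Hence $M(iK)\to B_E$ almost surely.

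Put $M(\bar\zeta)=M(\zeta)^*$. The first identity in (7) holds within the upper half-plane because $\int\mathrm d\xi/((\xi-\zeta)(\xi-\zeta'))=0$ there. It holds for $\zeta'=\bar\zeta$ because $\operatorname{Im}B_E=\pi\int P_y\,\mathrm d\sigma_E$. Also $\sum_j(1+\xi_j^2)^{-1}<\infty$ almost surely, so $G(\zeta)$ is bounded.

Thus $\Pi$ is almost surely balanced. It remains balanced when finitely many points are added.

The next identity is an analogue of the exact averaging in the Lloyd model; compare [AW].

**Lemma 11.** *Let $S=\{(\xi_i,y_i)\}_{i=1}^k$ be a fixed finite configuration, and let $\mathbb T=(T(y_i,y_j))_{i,j}$. For $t\ge0$,*
$$\mathbb E\big[\mathrm e(-tH(\Pi\cup S))\big]_{S\times S}=\mathrm e\big(-t(\Xi_S+\mathbb T)\big).$$

*Proof.* Put $\mathbb T(z)_{ij}=\langle\phi_{y_i},(J+M_\Pi(z))^{-1}\phi_{y_j}\rangle$. Then $\operatorname{Im}\mathbb T(z)\le0$ in the upper half-plane. By (9) and the Woodbury identity, the $S\times S$ block of the resolvent of $H(\Pi\cup S)$ is $(\Xi_S-\zeta+\mathbb T(\zeta))^{-1}$.

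Fix $\zeta$ in the upper half-plane, and consider
$$z\longmapsto\mathbb E\,(\Xi_S-\zeta+\mathbb T(z))^{-1}.$$
The integrand is bounded by $1/\operatorname{Im}\zeta$, so this function is analytic. By stationarity of $\Pi$, it does not depend on $\operatorname{Re}z$. It is therefore constant.

Letting $z=iK\to i\infty$ shows that its value is $(\Xi_S-\zeta+\mathbb T)^{-1}$. Now take $z=\zeta$ and use uniqueness of Laplace transforms. ∎

**Proposition 12.** *Add any point $x_1=(\xi_1,y)$ to $\Pi$, with basis vector $e_1$. Define $U^\pm$ using $H(\Pi\cup\{x_1\})$. For every bounded measurable $\beta$,*
$$\mathbb E\langle U^-e_1,\beta U^+e_1\rangle=\mathbb E_y\big[\beta(Y_t)\,\mathrm e(-\eta\cdot X_t)\big].\tag{14}$$

*Proof.* We use two standard facts [LP, Chs. 4 and 18]. The first is the Mecke formula
$$\mathbb E\sum_{x\in\Pi}\Psi(x,\Pi)=\int\mathbb E\,\Psi(x,\Pi\cup\{x\})\,\mu_E(\mathrm dx).$$
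The second is the Fock space isometry. For square-integrable functionals $Z,Z'$,
$$\mathbb E\,Z\overline{Z'}=\sum_{n\ge0}\frac1{n!}\int\mathbb E[D_{z_1}\cdots D_{z_n}Z]\ \overline{\mathbb E[D_{z_1}\cdots D_{z_n}Z']}\ \mu_E^{\otimes n}(\mathrm dz),$$
where $D_zZ(\Pi)=Z(\Pi\cup\{z\})-Z(\Pi)$.

The left side of (14) is $\mathbb E\sum_j\beta(y_j)U^+_{j1}\overline{U^-_{j1}}$. Apply the Mecke formula to the terms $j\ne1$, and then apply the isometry to every term. This gives
$$\sum_{k\ge1}\sum_{\ell=1}^k\frac1{(k-1)!}\int\beta(y_\ell)\,A_\ell^+\,\overline{A_\ell^-}\prod_{i=2}^k\mu_E(\mathrm dx_i),\tag{15}$$
where
$$A_\ell^\pm=\sum_{\{1,\ell\}\subset S\subset\{1,\dots,k\}}(-1)^{k-|S|}\ \mathbb E\,U_{\ell1}^\pm\big(\Pi\cup\{x_i:i\in S\}\big).$$
The series (15) converges absolutely, by Cauchy–Schwarz and unitarity.

By Lemma 7, adding $\pm\frac12\eta\cdot v$ to $H$ amounts to replacing each $\xi$ by $\xi\pm\frac12\eta\cdot v(y)$. This shear preserves the law of $\Pi$. So Lemma 11 computes each expectation in $A_\ell^\pm$.

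Expand the resulting finite matrix exponentials in their off-diagonal entries, by Duhamel's formula. The alternating sum over $S$ keeps exactly the paths that visit every vertex. If a path visits $i$ exactly $n_i$ times and spends total time $u_i$ there, its individual holding times contribute $u_i^{n_i-1}/(n_i-1)!$. Hence
$$A_\ell^\pm=\int_{\mathbb R_{\ge0}^k}g_\ell(u)\prod_i\mathrm e\Big(-u_i\big(\xi_i\pm\tfrac12\eta\cdot v(y_i)+T(y_i,y_i)\big)\Big)\,\delta\Big(t-\sum_i u_i\Big)\,\mathrm du .$$
Plancherel's theorem in $\xi_2,\dots,\xi_k$ now turns (15) into (1), with $\Psi(X,Y)=\beta(Y)\mathrm e(-\eta\cdot X)$. ∎

### Proof of Theorem 2

Put $F=\varepsilon^{d/2}$. For bounded $\xi_p$,
$$F(p)-r^{-d}E^{d/2}=\tfrac d2E^{d/2-1}\xi_p+o(1),\qquad rp=\hat p\sqrt{E/\varepsilon(\hat p)}+o(1).$$
By subtraction, Poisson convergence on $[0,L]$ implies Poisson convergence on every interval $[c_1L,c_2L]$. It therefore holds for any absolutely continuous law of the rescaled energy, jointly with that energy.

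Average over $\alpha$ and use the change of variables above. This shows that $(E,\Pi^r)$ converges in law to $(E,\Pi)$, where $\Pi$ is conditionally Poisson of intensity $\mu_E$.

Apply Proposition 10, the Mecke formula and (14). Since $\mathrm dE\,\sigma_E(\mathrm dy)=\mathrm dy$, we obtain
$$I_r(t)\to\iint\tilde a(\eta,y)\,\mathbb E_y\big[\overline{\tilde b(\eta,Y_t)}\,\mathrm e(-\eta\cdot X_t)\big]\,\mathrm dy\,\mathrm d\eta .$$
This is the stated limit, by Plancherel's theorem. The last assertion of the theorem follows from Theorem 1(a) and Fubini's theorem in $(\omega,\alpha)$. ∎

### Proof of Theorem 3

Taking $\beta=1$ and $\eta=0$ in (14) shows that (1) is a probability law.

We first show that the relevant eigenstates have nonzero mean velocity. The argument combines rank-one perturbation theory with analytic continuation, in the spirit of Thomas's proof that periodic Schrödinger operators have no flat bands.

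Fix a balanced $\Pi$, and put $H_\xi=H(\Pi\cup\{(\xi,y)\})$. By Lemma 7, $H_\xi=H_0+\xi|e_1\rangle\langle e_1|$. Let $\mathcal R_\xi$ be its resolvent, and let $G_\xi(\zeta)=\langle e_1,\mathcal R_\xi(\zeta)e_1\rangle$. The rank-one perturbation formula shows that $1/G_\xi=\xi+1/G_0$, and that
$$\psi(\zeta)=\mathcal R_\xi(\zeta)e_1/G_\xi(\zeta)$$
is independent of $\xi$. This function is meromorphic on $\mathbb C$, because the resolvent is compact.

As $\zeta\to\pm i\infty$, we have $\psi(\zeta)\to e_1$. Therefore the meromorphic function
$$m(\zeta)=v(y)\cdot\langle\psi(\bar\zeta),v\,\psi(\zeta)\rangle$$
tends to $|v(y)|^2>0$. Its zeros, together with the spectrum of $H_0$, form a countable set $Z$.

Call an eigenvalue of $H_\xi$ *visible* if its eigenspace is not orthogonal to $e_1$. At a visible eigenvalue, $\xi+1/G_0$ vanishes. So a given number is visible for at most one $\xi$. For all but countably many $\xi$, no visible eigenvalue lies in $Z$.

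For such $\xi$, each visible eigenvalue $\lambda$ is simple. Otherwise it would have an eigenvector orthogonal to $e_1$, which would also be an eigenvector of $H_0$. Its normalised eigenvector $\psi_\lambda$ is proportional to $\psi(\lambda)$. Since $m(\lambda)\ne0$,
$$V_\lambda:=\langle\psi_\lambda,v\,\psi_\lambda\rangle\ne0 .$$

First-order perturbation theory for an isolated simple eigenvalue gives, as $t\to\infty$,
$$\mathrm e\Big(-t\Big(H_\xi\pm\frac{\eta\cdot v}{2t}\Big)\Big)\psi_\lambda=\mathrm e\big(-t\lambda\mp\tfrac12\eta\cdot V_\lambda\big)\psi_\lambda+o(1).$$
Use (14) with $\beta=1$ and with $\eta/t$ in place of $\eta$, and average over $\xi\in[0,1]$. Expand $e_1$ in visible eigenvectors. Dominated convergence gives
$$\mathbb E_y\,\mathrm e(-\eta\cdot X_t/t)\to\int_0^1\mathbb E\sum_{\lambda\text{ visible}}|\langle\psi_\lambda,e_1\rangle|^2\,\mathrm e(-\eta\cdot V_\lambda)\,\mathrm d\xi .$$
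The right side is the characteristic function of a probability law with no atom at $0$. Since $X_t/t$ is uniformly bounded, its second moment converges as well. ∎
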